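# Density of states and spectral gaps of planar Schrödinger operators with bounded potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the integrated density of states of $-\Delta+V$ on $\mathbb R^2$ equals $(\lambda-\bar V)/4\pi+O(\lambda^{-1/3}\log^3\lambda)$ for every bounded potential $V$ with mean $\bar V$. The exponent $1/3$ cannot be improved, even for continuous limit-periodic potentials. In particular, for an arbitrary bounded potential, a spectral gap at energy $\lambda$ has length $O(\lambda^{-1/3}\log^3\lambda)$.

## Introduction

The high energy behaviour of the integrated density of states $N(\lambda)$ of $-\Delta+V$ is well understood when $V$ is smooth and periodic. After work of Helffer and Mohamed ([HM]), Karpeshina ([Kar]) and Sobolev ([So]), Parnovski and Shterenberg obtained a complete asymptotic expansion, first in the plane ([PS1]) and then in every dimension ([PS2]). The second paper also covers almost periodic potentials under arithmetic conditions on the frequencies. On the line, it suffices that $V$ and all its derivatives be bounded ([GPS]).

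Much less is known when $V$ is only bounded. In the plane, the variational principle gives $N(\lambda)=\lambda/4\pi+O(1)$ (see [Sh]), and this error is as large as the expected second term $-\bar V/4\pi$. The inequality of Frank, Lewin, Lieb and Seiringer ([FLLS]) controls the primitive of $N$ to second order in $V$, but for $N$ itself it again yields $O(1)$. We know of no earlier power saving that holds for all bounded potentials.

Here we determine the order of the remainder up to a power of the logarithm. If $|V|\le M$ and $\lambda\ge 2M$, then

$$\Big|N(\lambda)-\frac{\lambda-\bar V}{4\pi}\Big|\le C\,M^{4/3}\lambda^{-1/3}\log^3(\lambda/M)$$

with an absolute constant $C$, and neither exponent can be improved. No smoothness, recurrence or randomness is assumed. The same quantity bounds the length of every spectral gap at energy $\lambda$. This replaces the Bethe–Sommerfeld property in a class where the spectrum may be a Cantor set ([DFG]). At a fixed positive energy, it says that a potential of size $\delta$ opens gaps of length at most $\delta^{4/3+o(1)}$. On the line, such gaps can have length of order $\delta$.

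To see where the exponent comes from, scale the energy to $1$. A frequency $q$ of $V$ couples the unit circle with its translate by $q$. The two circles meet transversally unless $|q|$ is close to $0$ or to $2$. This geometry was used for random potentials by Schlag, Shubin and Wolff ([SSW]). At energy resolution $\gamma$, the frequencies near $|q|=2$ contribute $\delta^2\gamma^{-1/2}$ in second order, and this equals $\gamma$ when $\gamma=\delta^{4/3}$.

The difficulty lies in the frequencies near $0$. They move energies by $\delta$, which is much larger than $\gamma$, so they cannot be treated as a perturbation. We put them into the unperturbed operator. We then show that its states are close to free waves, multiplied by an eikonal phase, on most rectangles in most directions. The rectangles depend on the angle at which the two circles meet. In this way the rest of $V$ becomes a relatively small form plus a form of small rank, as in Cwikel's method ([C]).

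Section 1 treats slowly varying potentials. Section 2 contains the estimate for the remaining frequencies. In Section 3 we combine the two to obtain the asymptotic formula (3.2), apply it to gaps (3.3), and construct the examples (3.5).

## 1. Slowly varying potentials

The goal of this section is Lemma 1.6. In Sections 1 and 2 all potentials are periodic. The constants in $\lesssim$ do not depend on the period.

**Definition 1.1.** Fix a lattice $p\mathbb Z^2$ with cell $\Lambda$, and let $D=-i\nabla$. For an operator $B$ commuting with the lattice translations, with Bloch fibres $B(\theta)$, put

$$\tau(B)=|\Lambda|^{-1}\operatorname{Tr}(1_\Lambda B1_\Lambda)=(2\pi)^{-2}\int\operatorname{Tr}B(\theta)\,d\theta .$$

We write $\|B\|_j=\tau(|B|^j)^{1/j}$. The ordinary Schatten norms are denoted by $\|\cdot\|_{S_j}$. A function of $k$ and the corresponding function of $D$ are denoted by the same letter.

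For a periodic function $F=\sum F_qe^{iq\cdot x}$, set $[F]^2=\sum|F_q|^2$. Then

$$\|f(D)Fg(D)\|_2^2=(2\pi)^{-2}\sum_q|F_q|^2\int|f(k+q)g(k)|^2\,dk. \tag{1.1}$$

Let $d(B,x)$ be the $L^2$ norm of the row $B(x,\cdot)$ of the kernel of $B$. Then $\|FB\|_2\le[F]\sup_xd(B,x)$ and $\|gB\|_{S_2}^2=\int|g(x)|^2d(B,x)^2dx$.

**Lemma 1.2.** *Let $K_y,B_y,C_y$ $(y\in\mathbb R^2)$ be families of operators, covariant under lattice translations, for which the integrals below converge weakly. Let $\mathbf E$ denote the average over $y\in\Lambda$. Then*

$$\Big\|\int K_y\,dy\Big\|_1\le\mathbf E\|K_y\|_{S_1},\qquad \Big\|\int B_y^*C_y\,dy\Big\|_2^2\le\Big\|\int B_y^*B_y\,dy\Big\|\ \mathbf E\|C_y\|_{S_2}^2 .$$

*The same holds if the integrals and averages include a sum over a finite index set.*

*Proof.* By covariance, $|\Lambda|^{-1}\int\|C_y1_\Lambda\|_{S_2}^2dy=\mathbf E\|C_y\|_{S_2}^2$. If $K=\int B_y^*C_y\,dy$, then $K^*K\le\|\int B_y^*B_y\,dy\|\int C_y^*C_y\,dy$. This gives the second inequality.

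For the first, write $K_y=B_y^*C_y$ with $\|B_y\|_{S_2}^2=\|C_y\|_{S_2}^2=\|K_y\|_{S_1}$. Write $|K|=J^*K$ with $J$ a periodic partial isometry. Now apply the Cauchy–Schwarz inequality to $\tau(|K|)=\tau(\int(B_yJ)^*C_y\,dy)$. ∎

Fix an even smooth function $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $V$ be real and periodic with $|V|\le\delta$, where $\delta$ is small. Put

$$r=\delta^{2/3},\qquad \gamma=\delta^{4/3},\qquad L=\log(1/\delta).$$

Thus $\gamma=r^2=\delta^2/r=\delta\sqrt r$. Write $V=U+W$, where $U$ is the function $\zeta(|D|/r)V$. Then $|\partial^\alpha U|\lesssim\delta r^{|\alpha|}$ and $|W|\lesssim\delta$. The frequencies of $U$ satisfy $|q|\le2r$, and those of $W$ satisfy $|q|>r$. Set

$$h(k)=|k|^2-1,\qquad A=h+U,\qquad P_\omega=1_{[-\omega,\omega]}(A),\qquad w=(|A|+\gamma)^{-1/2}.$$

Given a unit vector $e$, we use coordinates $(x_1,x_2)$ and $(k_1,k_2)$ in the frame $(e,e^\perp)$, and put $\Sigma_n=\{n\le x_1<n+1\}$. Fix a finite set of real functions in $C_c^\infty(\mathbb R^2)$ with the following property. For each $e$, one of them, denoted by $\chi^\flat$, equals $1$ for $|k-e|\le1/10$ and vanishes for $|k-e|\ge1/2$.

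The next lemma is a positive commutator estimate in the manner of [Kat].

**Lemma 1.3.** *For $\gamma\le\omega\le1$ we have $\|1_{\Sigma_n}\chi^\flat P_\omega\|^2\lesssim\omega$. Moreover, $\|1_{\Sigma_n}\chi^\flat w\|^2\lesssim L$.*

*Proof.* Take a real Schwartz function $\psi_0$ with $\psi_0\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\psi_0\subset[-1/8,1/8]$. Let $\psi=\psi_0(x_1-n)$ and $g(x_1)=\int_{-\infty}^{x_1}\psi^2$. Then $i[A,g]=2\psi D_1\psi$.

Let $u=P_\omega u$ and $v=\chi^\flat u$. Since $\|[U,\chi^\flat]\|\lesssim\|\nabla U\|_\infty\lesssim\gamma$, we have $\|Av\|\lesssim\omega\|u\|$. The Fourier transform of $\psi v$ is supported in $\{k_1\ge1/4\}$. Hence

$$\tfrac12\|\psi v\|^2\le\langle v,i[A,g]v\rangle\le2\|g\|_\infty\|v\|\,\|Av\|\lesssim\omega\|u\|^2 .$$

The second statement follows from $w^2\lesssim1+\sum\omega^{-1}P_\omega$, where the sum is over $\omega=2^j\gamma\le1$, $j\ge0$. ∎

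**Definition 1.4.** Put $\beta_0=2\pi\cdot2^{-16}$, $c_0=\beta_0/100$, $m(t)=\zeta(t/c_0)$ and $a=m(h)$. Let $\beta\le\beta_0$. A *$\beta$-cap at $e$* is a real smooth function $\chi$ supported in

$$\{|h|\le2c_0,\ k_1>0,\ |k_2|\le100\beta\}$$

such that $|\partial_1^i\partial_2^j\chi|\lesssim_{i,j}\beta^{-j}$. Note that $\chi=\chi\chi^\flat$, and that the convolution kernel satisfies

$$|\check\chi(x)|\lesssim_j\beta(1+|x_1|+\beta|x_2|)^{-j}\quad\text{for all }j. \tag{1.2}$$

A fixed real smooth function supported in $\{|h|\le2c_0\}$ is a finite sum of $\beta_0$-caps.

**Lemma 1.5.** *Let $\chi$ be a $\beta$-cap at $e$.*

(1) *If $B$ has kernel $b(x,z)$, then $d(B\chi^\flat w,x)\lesssim\sqrt L\sum_n\|b(x,\cdot)\|_{L^2(\Sigma_n)}$.*

(2) *For every $\ell\ge1$ and every real function $S$,*
$$d(\chi w,x)+d\big(m(\ell h)\chi e^{-iS}\chi^\flat w,x\big)\lesssim\sqrt{\beta L}.$$

(3) *For $\gamma\le\omega\le1$ we have $\|(1-a)^{1/2}P_\omega\|_2\lesssim\omega+\delta$ and $\tau(P_\omega)\lesssim\omega$.*

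*Proof.* Part (1) follows from Lemma 1.3 and the triangle inequality. The bound for $\chi w$ follows from (1) and (1.2).

For fixed $k_2$, the function $k_1\mapsto m(\ell h)\chi$ is supported in an interval of length $O(1/\ell)$, and its $j$-th derivative is $O(\ell^j)$. It vanishes for $|k_2|>100\beta$. By Plancherel's theorem in $x_2$, the convolution kernel of $m(\ell h)\chi$ has norm $\lesssim\sqrt\beta\,\ell^{-1}(1+|n|/\ell)^{-2}$ in $L^2(\Sigma_n)$. So (1) gives the rest of (2).

Since $(1-a)^{1/2}/h\in L^2$ and $\|hP_\omega\|\lesssim\omega+\delta$, the first bound in (3) holds. The argument for $\chi w$, applied to $P_\omega$, gives $d(aP_\omega,x)\lesssim\sqrt\omega$. Thus $\tau(P_\omega)\lesssim\omega+(\omega+\delta)^2\lesssim\omega$. ∎

**Lemma 1.6.** *Let $\bar V$ be the mean of $V$. For $|E|\le\gamma$,*

$$\tau\big(1_{(-\infty,E]}(A)\big)=\frac{1-\bar V}{4\pi}+O(\gamma L).$$

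*Proof.* Let $\Phi$ be smooth, equal to $1$ on $(-\infty,-1]$, and such that $\Phi(t)+\Phi(-t)=1$. Put $\Phi_\eta(t)=\Phi(t/\eta)$. By 1.5(3), it suffices to compute $\tau(\Phi_\gamma(A))$. Below, $\lambda_i$ denotes the eigenvalues of a Bloch fibre, matrix elements refer to its eigenvectors, and $g^{[1]},g^{[2]}$ are divided differences.

Let $G(t)=\tau(\Phi_r(h+tU))$. The free density of states is the constant $1/4\pi$, so $G(0)=1/4\pi$ and $G'(0)=-\bar V/4\pi$. The contribution of a fibre to $G''(t)$ is $\sum_{i,j}(\Phi_r')^{[1]}(\lambda_i,\lambda_j)|U_{ij}|^2$. The coefficient is $O(r^{-2})$, and it vanishes unless $\lambda_i$ or $\lambda_j$ lies in $[-r,r]$. Applying 1.5(3) to $tU$, we get $|G''(t)|\lesssim r^{-2}\delta^2r=\gamma$. Therefore

$$\tau(\Phi_r(A))=(1-\bar V)/4\pi+O(\gamma).$$

One passes from $r$ to $\gamma$ in $O(L)$ steps of ratio at most $2$. So it remains to show that $|\tau(f(A))|\lesssim\gamma$ for $f=\Phi_\eta-\Phi_{\eta'}$, where $\gamma\le\eta\le r$ and $\eta\le\eta'\le2\eta$. Since $f$ is odd, $f=g'$ with $g$ supported in $[-2\eta,2\eta]$, $|g|\lesssim\eta$ and $|g''|\lesssim1/\eta$.

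Let $b(k)=a(k)k/(2|k|^2)$. The vector field $\theta\mapsto\operatorname{Tr}\big(b(D+\theta)g(A(\theta))\big)$ is periodic, so its divergence has integral zero. This divergence equals

$$\operatorname{Tr}\big((\operatorname{div}b)g(A)\big)+2\sum_{i,j}g^{[1]}(\lambda_i,\lambda_j)\,b_{ji}\cdot(D+\theta)_{ij}.$$

The first term contributes $O(\eta^2)$. In the second, substitute

$$g^{[1]}(\lambda_i,\lambda_j)=f(\lambda_j)+(\lambda_i-\lambda_j)g^{[2]}(\lambda_i,\lambda_j,\lambda_j).$$

Since $2b\cdot k=a$, the term $f(\lambda_j)$ contributes $\tau(af(A))$. For the other term, use $(\lambda_i-\lambda_j)(D+\theta)_{ij}=[U,D]_{ij}$ and $\|[U,D]\|\lesssim\delta r$. The factor $g^{[2]}$ is $O(1/\eta)$, and it vanishes unless $\lambda_i$ or $\lambda_j$ lies in $[-2\eta,2\eta]$. By the Cauchy–Schwarz inequality, this term contributes $O(\eta^{-1}\delta r\,\tau(P_{2\eta}))=O(\delta r)$.

Hence $|\tau(af(A))|\lesssim\gamma$. Finally, $|\tau((1-a)f(A))|\lesssim(\eta+\delta)^2\lesssim\gamma$ by 1.5(3). ∎

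## 2. Bilinear estimates near the unit circle

The operator $wWw$ need not have small norm. We will show that it is the sum of an operator with small trace norm and an operator with small Hilbert–Schmidt norm (2.7). This is the input for the variational argument in 3.2. We begin with an angular decomposition of the kind used in bilinear restriction theory ([TVV]).

**Definition 2.1.** Let $r<\beta\le\beta_0$. A *block* is an operator $\chi'F\chi$, where $F$ is a trigonometric polynomial, $\chi$ is a $\beta$-cap at $e$, $\chi'$ is a $\beta$-cap at $e'$, and one of the following holds:

(a) $e'=e$, and $|q|\le\beta$ and $|h(k+q)-h(k)|\ge\beta r$ for every frequency $q$ of $F$ and every $k\in\operatorname{supp}\chi$;

(b) $e'=e$, and $\beta/2\le|q|\le\beta$ for every frequency $q$ of $F$;

(c) $e'=-e$, and $|\det(k,k')|\ge4\beta$ for all $k\in\operatorname{supp}\chi$ and $k'\in\operatorname{supp}\chi'$.

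A *$\beta$-family* is a collection of blocks such that $\sum[F]^2\lesssim\delta^2$ and each arc of length $\beta$ contains the direction $e$ of $O(1)$ blocks. In particular, it has $O(1/\beta)$ members, and $\sum\chi^2+\sum\chi'^2\lesssim1$.

**Lemma 2.2.** *We have $aWa=B_0+B_*+\sum_\beta B_\beta$, with $O(L)$ values of $\beta$, where:*

(1) *$B_\beta$ is the sum of a $\beta$-family;*

(2) *$\|wB_*w\|_1\lesssim\gamma L$;*

(3) *$B_0$ is a sum of $O(1)$ terms $aF\chi$, where $[F]\lesssim\delta$ and $\chi$ is a fixed smooth function supported in $\{|h|\le 2c_0\}$. For each term, one of the inequalities $|h(k+q)-h(k)|\ge\beta_0r$ and $|\det(k,q)|\ge\beta_0^2$ holds for all frequencies $q$ of $F$ and all $k\in\operatorname{supp}\chi$.*

*Proof.* Only the frequencies with $r<|q|\le3$ contribute to $aWa$. Let $\beta$ run over the numbers $2^{-j}\beta_0$, down to the value $\beta_*\in(r/2,r]$. Partition the unit circle into nested dyadic arcs $I$ of length $\beta$, with midpoints $e_I$. We treat two cases together.

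- In the *forward* case, $W_I$ is the part of $W$ with $q/|q|\in I$ and $|q|\le\beta$, and $n_I=e_I$.
- In the *backward* case, $W_I$ is the part with $q/|q|\in I$ and $\beta_0<|q|\le3$, and $n_I=e_I^\perp$.

Put $\chi_I(k)=a(k)\zeta(k\cdot n_I/20\beta)$. Let $B_0$ be the sum of the terms $aW_I(a-\chi_I)$ with $|I|=\beta_0$, over both cases. On the support of $a-\chi_I$ we have $|k\cdot n_I|\ge20\beta_0$. This gives the first inequality of (3) in the forward case, and the second in the backward case.

If $J$ runs over the two halves of $I$, then

$$aW_I\chi_I=\sum_JaW_J\chi_J+\sum_JaW_J(\chi_I-\chi_J)+a\Big(W_I-\sum_JW_J\Big)\chi_I .$$

For $\beta>\beta_*$, let $B_\beta$ be the sum of the last two expressions over $|I|=\beta$ and over both cases. Let $B_*$ be the sum of the terms $aW_I\chi_I$ with $|I|=\beta_*$. The decomposition follows by telescoping.

On the support of $\chi_I-\chi_J$ we have $10\beta\le|k\cdot n_J|\le41\beta$. In the forward case, the input symbols split into two opposite caps. Since $|q|\le\beta$, the factor $a$ on the left may be replaced by a cap in the same direction as the input. The terms with $\chi_I-\chi_J$ are of type (a), because $|2k\cdot q+|q|^2|\ge17\beta|q|$. The last term is of type (b).

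In the backward case the last term vanishes. Use the frame $(e_J,n_J)$, and let $k\in\operatorname{supp}(\chi_I-\chi_J)$ and $k'=k+q\in\operatorname{supp}a$. We have $q_1>\beta_0/2$ and $|q_2|\le\beta$. If $k_1$ and $k_1'$ had the same sign, then $q_1\le|k_1^2-k_1'^2|\le4c_0+100\beta^2<\beta_0/2$. Hence $k_1<0<k_1'$. Also $k_2$ and $k_2'$ have the same sign, and $9\beta\le|k_2'|\le42\beta$. Split according to this sign, and replace the factor $a$ on the left by a cap supported where $k_2'$ has this sign and $8\beta\le|k_2'|\le50\beta$. The two summands of $k_1k_2'-k_2k_1'$ then have the same sign, so the blocks are of type (c). Parseval's identity gives $\sum[F]^2\lesssim\delta^2$, which proves (1).

In each term of $B_*$, the symbols on the two sides may be taken to be sums $\chi,\chi'$ of two $\beta_*$-caps. By 1.5(2),

$$\|w\chi'W_I\chi w\|_1\le\|\chi'w\|_2\|W_I\chi w\|_2\lesssim rL[W_I].$$

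There are $O(1/r)$ terms, so the sum is $\lesssim L\delta\sqrt r=\gamma L$. ∎

**Definition 2.3.** Fix a $\beta$-family. Put

$$\ell=\frac1{\beta r},\qquad Q=\frac\ell r,\qquad w_0=wP_{1/\ell}.$$

Note that $1/\ell>\gamma$. Fix a real even Schwartz function $\varphi$ with $\int\varphi^3=1$ and with $\hat\varphi$ supported in the disc of radius $c_0$. For a direction $e$ and $y\in\mathbb R^2$, define

$$\varphi_y(x)=\varphi\Big(\frac{x_1-y_1}\ell,\ r(x_2-y_2)\Big),\qquad \langle x\rangle=1+\frac{|x_1-y_1|}\ell+r|x_2-y_2|,$$

$$S(x)=-\frac12\int_{y_1}^{x_1}U(t,x_2)\,dt,\qquad \varepsilon(y)=\sqrt{r/\beta}+\sup_x\,\langle x\rangle^{-3}\Big(\frac{|\partial_2S|}r+\frac{|\partial_2^2S|}{r^2}\Big).$$

Thus $S$ is the usual eikonal phase, and $Q$ is the area of the rectangle on which we use it. Replacing $e$ by $-e$ changes the sign of $S$ and leaves $\varphi_y$, $\langle x\rangle$ and $\varepsilon$ unchanged.

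**Lemma 2.4.** *The sum of $\mathbf E\,\varepsilon^2$ over the blocks of the family is $\lesssim L^2r/\beta^2$.*

*Proof.* The term $\sqrt{r/\beta}$ contributes $O(r/\beta^2)$. Split $U$ into $O(L)$ parts $U_\sigma$, where $\sigma=2^j/\ell$ with $j\ge0$. The first part contains the frequencies with $|q\cdot e|\le1/\ell$. The others contain those with $\sigma/2<|q\cdot e|\le\sigma$. Let $S_\sigma$ be the corresponding part of $S$, and let $f$ be $r^{-1}\partial_2S_\sigma$ or $r^{-2}\partial_2^2S_\sigma$.

The Sobolev inequality in each variable, on rectangles with sides $1/\sigma$ and $1/r$, gives

$$\sup_x\langle x\rangle^{-6}|f|^2\lesssim\sigma r\sum_{i,j\in\{0,1\}}\int\langle x\rangle^{-6}\,|\sigma^{-i}r^{-j}\partial_1^i\partial_2^jf|^2\,dx .$$

Average over $y$ with $x-y$ fixed. By Parseval's identity,

$$\mathbf E|\sigma^{-i}r^{-j}\partial_1^i\partial_2^jf|^2\lesssim\frac{\langle x\rangle^2}{\sigma^2r^2}\sum_{|q\cdot e|\le\sigma}|q|^2|U_q|^2 .$$

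Therefore

$$\mathbf E\sup_x\langle x\rangle^{-6}|f|^2\lesssim\frac\ell{\sigma r^2}\sum_{|q\cdot e|\le\sigma}|q|^2|U_q|^2 .$$

For $0<|q|\le2r$ we have $\sigma\ge\beta|q|/2$. So the number of blocks with $|q\cdot e|\le\sigma$ is $O(\sigma/(\beta|q|))$. The sum over the blocks is thus $\lesssim\ell\delta^2/(\beta r)=r/\beta^2$. Adding the parts costs a factor $L^2$. ∎

**Lemma 2.5.** *For a $\beta$-cap $\chi$ at $e$, put*

$$X=\chi^\flat w_0,\qquad Z=\varphi_y\chi w_0,\qquad G=\varphi_y\,m(\ell h)\chi e^{-iS}X .$$

*Then*

$$d(Z,x)+d(G,x)\lesssim\sqrt{\beta L}\,|\varphi_y(x)|,\qquad \|G\|\lesssim\sqrt{\ell L}. \tag{2.1}$$

*If $\varepsilon(y)\le1$, then $Z=e^{iS}G+R+T$, where*

$$\|R\|_{S_2}\lesssim\varepsilon\sqrt{\beta LQ},\qquad \sum Q^{-1}\int_{\{\varepsilon\le1\}}T^*T\,dy\lesssim\ell . \tag{2.2}$$

*The sum may be taken over the caps $\chi$, or over the caps $\chi'$, of the family.*

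*Proof.* We use the following fact. A symbol $s$ with $|\partial_1^i\partial_2^js|\lesssim\ell^ir^{-j}$ for all $i,j$ defines a bounded operator on $L^2(\langle x\rangle^{-n}dx)$ for every $n$. After rescaling, this is the statement that a function with bounded derivatives is a multiplier of the Sobolev spaces. It applies to $g(\ell h)$ times a smooth cutoff adapted to $|k_1|\lesssim1$, $|k_2|\lesssim\beta$, whenever $g$ and its derivatives are bounded. Indeed, $\ell\beta=1/r$ and $\ell\le r^{-2}$.

The first bound in (2.1) is 1.5(2). By the fact just stated and Lemma 1.3, $\|G\|\lesssim\|\langle x\rangle^{-2}X\|\lesssim\sqrt{\ell L}$.

Suppose that $\varepsilon\le1$, and put $\tilde Z=\chi e^{-iS}X$. The operator $\chi-e^{iS}\chi e^{-iS}$ has kernel $\check\chi(x-z)(1-e^{i(S(x)-S(z))})$. We have

$$|S(x)-S(z)|\lesssim\delta|x_1-z_1|+\varepsilon r|x_2-z_2|\,(\langle x\rangle+\langle z\rangle)^3,$$

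$$\langle z\rangle\le\langle x\rangle(1+|x_1-z_1|+\beta|x_2-z_2|).$$

Since $\delta\le\varepsilon$ and $r\le\beta$, it follows from (1.2) and 1.5(1) that

$$d(\chi X-e^{iS}\tilde Z,x)\lesssim\varepsilon\langle x\rangle^3\sqrt{\beta L}. \tag{2.3}$$

Since $2\partial_1S=-U$, a direct computation gives

$$he^{-iS}=e^{-iS}A+\big[(D_1-1)U-2D_2(\partial_2S)-i\Delta S-|\nabla S|^2\big]e^{-iS},$$

where the products are compositions of operators. On $\operatorname{supp}\chi$ we may write $k_1-1=(h-k_2^2)/(k_1+1)$. With $Y=AX$, we obtain

$$h\tilde Z=\chi e^{-iS}Y+hE_0+E_1,$$

where

$$E_0=\frac\chi{D_1+1}Ue^{-iS}X,\qquad E_1=-\chi\Big[\frac{D_2^2}{D_1+1}U+2D_2(\partial_2S)+i\Delta S+|\nabla S|^2\Big]e^{-iS}X .$$

Each term is a multiple of a cap, composed with a multiplication operator and with $X$. So (1.2) and 1.5(1) give $d(E_0,x)\lesssim\delta\sqrt{\beta L}$ and

$$d(E_1,x)\lesssim(\beta^2\delta+\beta\varepsilon r+\delta r+\varepsilon r^2+\delta^2)\langle x\rangle^6\sqrt{\beta L}\lesssim\frac\varepsilon\ell\langle x\rangle^6\sqrt{\beta L}.$$

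The last step uses $\varepsilon\ge\sqrt{r/\beta}$ and $\beta\ge r$.

Let $\nu(t)=(1-m(t))/t$, so that $1=m(\ell h)+\ell\nu(\ell h)h$. Then $Z=e^{iS}G+R+T$ with

$$R=\varphi_y(\chi X-e^{iS}\tilde Z)+e^{iS}\varphi_y\big((1-m(\ell h))E_0+\ell\nu(\ell h)E_1\big),$$

$$T=\ell\,e^{iS}\varphi_y\,\nu(\ell h)\chi e^{-iS}Y .$$

The ranges of $E_0$ and $E_1$ have Fourier support in $\operatorname{supp}\chi$. So the bound for $R$ follows from (2.3), the bounds for $E_0$ and $E_1$, and the multiplier fact with $n=16$.

It remains to estimate $T$. We have $Y=\chi^\flat Aw_0+[U,\chi^\flat]w_0$. Hence $\|Y\|^2\lesssim1/\ell+\gamma\lesssim1/\ell$, and the range of $Y$ has Fourier support in $\{|k|\ge1/4\}$. Given $u$, put $g=(1+iD_2/\beta)^{-1}Yu$. Then

$$\chi e^{-iS}Yu=\chi(1+iD_2/\beta)e^{-iS}g+\chi\,(i\partial_2S/\beta)\,e^{-iS}g .$$

Since $|\partial_2S|/\beta\le\langle x\rangle^3$, the multiplier fact gives $\|Tu\|\lesssim\ell\|\langle x\rangle^{-2}g\|$. Thus $Q^{-1}\int_{\{\varepsilon\le1\}}\|Tu\|^2dy\lesssim\ell^2\|g\|^2$.

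Only $O(1)$ different operators $Y$ occur, and $\sum_e(1+(k\cdot e^\perp/\beta)^2)^{-1}\lesssim1$ for $|k|\ge1/4$. Therefore $\sum\|g\|^2\lesssim\|u\|^2/\ell$, which completes the proof of (2.2). ∎

**Lemma 2.6.** *If $B_\beta$ is the sum of a $\beta$-family, then $wB_\beta w=K_1+K_2$ with $\|K_1\|_1\lesssim\gamma L^2$ and $\|K_2\|_2^2\lesssim\gamma L$.*

*Proof.* We have $\|w-w_0\|^2\le\ell$ and $\sum\chi'^2\lesssim1$. By 1.5(2),

$$\|(w-w_0)B_\beta w\|_2^2\lesssim\ell\sum\|F\chi w\|_2^2\lesssim\ell\beta L\delta^2=\gamma L .$$

The term $w_0B_\beta(w-w_0)$ is estimated in the same way, after taking adjoints.

Let primes denote the objects of 2.5 associated with $\chi'$. Then

$$w_0B_\beta w_0=\sum Q^{-1}\int Z'^*\varphi_yFZ\,dy .$$

Put $f(y)=Q^{-1/2}\|\varphi_yF\|_{L^2}$, so that $\sum\mathbf Ef^2\lesssim\delta^2$. By (2.1), each $C\in\{Z,G,Z',G'\}$ satisfies

$$\|C\|_{S_2}\lesssim\sqrt{\beta LQ},\qquad \big\||\varphi_yF|\,C\big\|_{S_2}\lesssim f\sqrt{\beta LQ}. \tag{2.4}$$

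If $\varepsilon>1$, the integrand therefore has trace norm $\lesssim\beta LQ\,\varepsilon f$. If $\varepsilon\le1$, write it as

$$(R'+T')^*\varphi_yFZ+(e^{iS'}G')^*\varphi_yF(R+T)+G'^*gG,\qquad g=\varphi_yFe^{i(S-S')} .$$

The integrals of the separate terms converge weakly, because $F$ is bounded and each factor $C$ satisfies $\int\|Cu\|^2dy\le\mathrm{const}\,\|u\|^2$.

By (2.2) and (2.4), the terms containing $R$ or $R'$ also have trace norm $\lesssim\beta LQ\,\varepsilon f$. By Lemmas 1.2 and 2.4, these terms and the points with $\varepsilon>1$ contribute to $\|K_1\|_1$ at most a constant times

$$\beta L\sum\mathbf E(\varepsilon f)\lesssim\beta L\cdot\frac{L\sqrt r}\beta\cdot\delta=\gamma L^2 .$$

The terms containing $T$ or $T'$ go into $K_2$. By 1.2, (2.2) and (2.4), the square of their norm $\|\cdot\|_2$ is $\lesssim\ell\beta L\delta^2=\gamma L$.

It remains to consider $G'^*gG$. The range of $G$ has Fourier support in

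$$\Omega=\operatorname{supp}(m(\ell h)\chi)+\Pi,\qquad \Pi=\{|k_1|\le c_0/\ell,\ |k_2|\le c_0r\}.$$

On $\Omega$, and on the corresponding set $\Omega'$, we have $|h|\le300c_0/\ell$. We claim that

$$|\Omega\cap(\Omega'-\xi)|\lesssim\frac1{\beta\ell^2}\qquad\text{for all }\xi\in\operatorname{supp}\hat g. \tag{2.5}$$

In cases (a) and (b) we have $S'=S$, so $\xi\in q+\Pi$ for some frequency $q$ of $F$. In case (a), adding two elements of $\Pi$ to a point of $q+\operatorname{supp}\chi$ changes $h$ by at most $600c_0/\ell$. Hence $|h(k+\xi)|\ge1/(2\ell)$ for $k\in\Omega$, and the set in (2.5) is empty.

In case (b), $\beta/4\le|\xi|\le2\beta$, and a point $k$ of the set satisfies $|2k\cdot\xi+|\xi|^2|\le\beta r$. So $k$ is almost orthogonal to $\xi$, and $|\det(k,k+\xi)|\gtrsim\beta$. In case (c) the same lower bound holds for every $\xi$, by the hypothesis on the supports. In both cases the map $k\mapsto(h(k),h(k+\xi))$ is at most two-to-one on the set, with Jacobian $\gtrsim\beta$. This proves (2.5).

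It follows that $\|1_{\Omega'}(D)\,g\,1_\Omega(D)\|_{S_2}\lesssim f\sqrt{Q/\beta}\,/\ell$. Consequently

$$\|G'^*gG\|_{S_1}\le\|G'\|_{S_2}\,\|1_{\Omega'}(D)\,g\,1_\Omega(D)\|_{S_2}\,\|G\|\lesssim LQf/\sqrt\ell .$$

By 1.2, the contribution to $\|K_1\|_1$ is $\lesssim L\ell^{-1/2}\sum\mathbf Ef\lesssim L\delta(\beta\ell)^{-1/2}=\gamma L$. ∎

**Lemma 2.7.** *We have $wWw=K_1+K_2$ with $\|K_1\|_1+\|K_2\|_2^2\lesssim\gamma L^3$.*

*Proof.* By Lemmas 2.2 and 2.6, only $W-aWa$ and $B_0$ remain. We put both into $K_2$.

Let $J=(1+|D|^2)^{1/2}$ and $\Theta=m(h/(\beta_0r))$. We claim that

$$\|J(1-a)w\|\lesssim1,\qquad \|(1-\Theta)w\|^2\lesssim1/r. \tag{2.6}$$

These bounds are clear on the ranges of $1-P_1$ and $1-P_r$, respectively. On the complementary subspaces, divide the symbol by $h$ and use

$$\|hwP_\omega\|\lesssim\sqrt\omega+\delta/\sqrt\gamma=\sqrt\omega+\sqrt r .$$

By (2.6), (1.1) and 1.5(2),

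$$\|w(W-aWa)w\|_2\lesssim\|Waw\|_2+\|J^{-1}WJ^{-1}\|_2\lesssim\delta\sqrt L .$$

Let $B=aF\chi$ be a term of $B_0$, and write

$$B=(1-\Theta)B+\Theta B(1-\Theta)+\Theta B\Theta .$$

By 1.5(2), $\|F\chi w\|_2+\|\bar Fa\Theta w\|_2\lesssim\delta\sqrt L$. With (2.6), this shows that the first two summands contribute $O(\delta^2L/r)=O(\gamma L)$ to $\|wBw\|_2^2$.

The third summand vanishes under the first alternative of 2.2(3). Under the second, put $v=(|h|+\delta)^{-1/2}$. Formula (1.1), with the change of variables $k\mapsto(h(k),h(k+q))$, gives $\|v\Theta B\Theta v\|_2^2\lesssim\delta^2L^2$. Since $(|h|+\delta)^2\lesssim(|A|+\delta)^2$ and the square root is operator monotone, $\|v^{-1}w\|^2\lesssim\delta/\gamma$. Hence

$$\|w\Theta B\Theta w\|_2^2\lesssim\delta^4L^2/\gamma^2=\gamma L^2 .\qquad∎$$

## 3. A two-term asymptotic formula for arbitrary bounded potentials

**Definition 3.1.** Let $V\in L^\infty(\mathbb R^2)$ be real, and let $H=-\Delta+V$. Let $\Lambda_n$ be squares whose sides tend to infinity. Suppose that the averages of $V$ over $\Lambda_n$ converge to $\bar V$, and that

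$$|\Lambda_n|^{-1}\operatorname{Tr}\big(1_{\Lambda_n}f(H)1_{\Lambda_n}\big)\to\int f\,dN\qquad\text{for all }f\in C_c(\mathbb R),$$

with $N(-\infty)=0$. We then call $N$ an *integrated density of states* of $V$, with mean $\bar V$.

Every such sequence of squares has a subsequence along which both limits exist. For periodic and almost periodic potentials, and almost surely for bounded ergodic ones with centred squares, $N$ and $\bar V$ have their usual meaning.

**Theorem 3.2.** *There is an absolute constant $C$ with the following property. Let $|V|\le M$, and let $N$ be an integrated density of states of $V$, with mean $\bar V$. Then, for all $\lambda\ge2M$,*

$$\Big|N(\lambda)-\frac{\lambda-\bar V}{4\pi}\Big|\le C\,M^{4/3}\lambda^{-1/3}\log^3(\lambda/M).$$

*Proof.* First let $V$ be periodic. Replacing $V$ by $\lambda^{-1}V(x/\sqrt\lambda)$, we may assume that $\lambda=1$ and $M=\delta$. Since $|N(1)-1/4\pi|\le\delta/4\pi$, we may also assume that $\delta$ is small.

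Let $P$ be the spectral projection of $|wWw|$ for $(1/4,\infty)$. By Lemma 2.7 and the Weyl inequalities for singular values in each fibre,

$$\tau(P)\le8\|K_1\|_1+64\|K_2\|_2^2\lesssim\gamma L^3 .$$

If $Pw^{-1}u=0$, then $|\langle u,Wu\rangle|\le\frac14\langle u,(|A|+\gamma)u\rangle$. Subject to this constraint, the form of $A+W=H-1$ is negative definite on the spectral subspace $\{A\le-\gamma\}$ and positive definite on $\{A>\gamma\}$. The variational principle in each fibre gives

$$\tau\big(1_{(-\infty,-\gamma]}(A)\big)-\tau(P)\le N(1)\le\tau\big(1_{(-\infty,\gamma]}(A)\big)+\tau(P).$$

Now apply Lemma 1.6.

In general, let $V_n$ be the periodic extension of $V|_{\Lambda_n}$, with integrated density of states $N_n$. Fix $t>0$. By the Feynman–Kac formula, the heat kernels of $V$ and $V_n$ are at most $e^{tM}/4\pi t$ on the diagonal. Their difference at $x\in\Lambda_n$ tends to $0$ as $\operatorname{dist}(x,\partial\Lambda_n)\to\infty$, uniformly in $n$. So the Laplace transforms of $dN_n$ converge to that of $dN$, and $N_n\to N$ at the points of continuity of $N$. The estimate passes to the limit at those points. It extends to all $\lambda\ge2M$ by monotonicity, together with the trivial bound near $\lambda=2M$. ∎

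The measure $dN$ is supported on the spectrum of $H$. This gives a statement in which no limit appears.

**Corollary 3.3.** *Let $V$ be any real measurable function on $\mathbb R^2$ with $|V|\le M$. If $\lambda\ge2M$ and $(\lambda,\lambda+t)$ does not meet the spectrum of $-\Delta+V$, then*

$$t\le C\,M^{4/3}\lambda^{-1/3}\log^3(\lambda/M).$$

*Proof.* Every point of $[0,\infty)$ is within distance $M$ of the spectrum, so $t\le2M\le\lambda$. Choose any integrated density of states of $V$. It is constant on $(\lambda,\lambda+t)$. Apply 3.2 near the two ends of this interval. ∎

We now turn to the examples. Their frequencies lie near the circle of radius $2\sqrt\lambda$, and their signs are chosen at random as in [SZ].

**Lemma 3.4.** *There is an absolute constant $c_1>0$ with the following property. Let $V_0$ be a real $p\mathbb Z^2$-periodic trigonometric polynomial of mean zero, and let $\kappa>0$. For every sufficiently large $\lambda$ there are $\lambda'\in[\lambda/2,3\lambda/2]$ and a real trigonometric polynomial $V_1$ of mean zero, whose period is a multiple of $p$, such that $|V_1|\le\kappa$ and*

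$$\Big|N_{V_0+V_1}(\lambda')-\frac{\lambda'}{4\pi}\Big|\ge c_1\kappa^{4/3}\lambda^{-1/3}(\log\lambda)^{-4/3}.$$

*Proof.* Put $\delta=\kappa/\lambda$, $L=\log(1/\delta)$ and

$$\eta=\delta^{4/3}L^{2/3},\qquad \alpha=c/L,\qquad v=(|h|+\eta)^{-1/2},$$

where $c$ is a small absolute constant. We scale the energy $\lambda$ to $1$. Then $V_0$ becomes a polynomial $\tilde V_0$ of size $O(\delta)$ whose frequencies have length comparable to $\sqrt\delta$. In the estimates for $\tilde V_0$, the constants may depend on $V_0$ and $\kappa$.

Let $\eta\le s\le t\le1/2$. In polar coordinates one sees that the set $\{|h(k)|\le s,\ |h(k+q)|\le t\}$ has area $O(st/|q|)$ if $|q|\le1$, and $O(s\sqrt t)$ if $1\le|q|\le3$. Summing over dyadic $s$ and $t$, we get

$$\int v(k)^2v(k+q)^2dk\lesssim\begin{cases}L^2/|q|,&0<|q|\le1,\\ \eta^{-1/2},&1\le|q|\le3.\end{cases} \tag{3.1}$$

*The new frequencies.* Choose a multiple of the period of $\tilde V_0$ in $[2\pi/\eta,4\pi/\eta]$. Let $n=\lfloor\eta^{-1/2}\rfloor$. For $1\le j\le n$, choose a point $q_j$ of the corresponding dual lattice within distance $\eta$ of $2(\cos(\pi j/n),\sin(\pi j/n))$. Put

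$$F(x)=2\alpha\eta\sum_{j=1}^n\pm\cos(q_j\cdot x).$$

Apply Hoeffding's inequality at the $O(\eta^{-3})$ points of a net of mesh $1/n$ in the period cell. Since the sum has gradient $O(n)$, there is a choice of signs with

$$\|F\|_\infty\lesssim\alpha\eta\sqrt{nL}\le c\,\delta .$$

So $|F|\le\delta$ if $c$ is small. We claim that

$$\|vFv\|_2^2\lesssim\alpha^2\eta,\qquad \|vFv\|\lesssim c. \tag{3.2}$$

The first bound follows from (1.1) and (3.1). By Schur's test,

$$\|vFv\|\le\alpha\sup_k\sqrt\eta\sum_{j,\pm}v(k\pm q_j).$$

If $|k|\notin[1/2,4]$, every term of the sum is $O(1)$. Otherwise the terms are comparable to the values of

$$\big(\big||k|^2+3+4|k|\cos\theta\big|+\eta\big)^{-1/2}$$

at $2n$ equally spaced angles. This function is at most $\eta^{-1/2}$, has at most four intervals of monotonicity, and has integral $O(L)$. So the supremum is $O(L)$, which proves (3.2).

*The old frequencies.* By (3.1), $\|v\tilde V_0v\|_2^2\lesssim\delta^{3/2}L^2$. Let $P=1_{\{|h|\le1\}}$, $K=Pv\tilde V_0vP$ and $\mu=\delta^{1/24}$. Define

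$$K''=K\,1_{\{|K|>\mu\}},\qquad B''=v^{-1}K''v^{-1},\qquad B'=\tilde V_0-B''.$$

The trace of the support projection of $B''$ and the norm $\|K''\|_1$ are both $O(\delta^{17/12}L^2)=o(\alpha^2\eta)$. Moreover,

$$\|B'\|\lesssim\mu,\qquad \|vB'v\|\lesssim\mu+\delta/\sqrt\eta=o(1),\qquad \|vB'v\|_2^2=o(\alpha^2\eta).$$

*The trace formula.* Put $B=F+B'$ and

$$\xi(E)=\tau\big(1_{(-\infty,E]}(h)\big)-\tau\big(1_{(-\infty,E]}(h+B)\big).$$

Let $f(E)=\eta/(E^2+\eta^2)$ and $R=(h-i\eta)^{-1}$. The spectral averaging formula ([BS]) in each fibre, followed by the resolvent expansion, gives

$$\int\xi f\,dE=\int_0^1\tau\big(Bf(h+tB)\big)dt=\tau(Bf(h))+\sum_{j\ge2}\frac{(-1)^{j-1}}j\operatorname{Im}\tau\big((BR)^j\big).$$

Since $|R|\le\sqrt2\,v^2$, we have

$$|\tau((BR)^j)|\le2^{j/2}\|vBv\|^{j-2}\|vBv\|_2^2 .$$

By (3.2), the series converges for small $c$, and the terms with $j\ge3$ sum to $O(c\,\alpha^2\eta)$. Both $F$ and $\tilde V_0$ have mean zero, so

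$$|\tau(Bf(h))|=|\tau(B''f(h))|\lesssim\|K''\|_1=o(\alpha^2\eta).$$

Also $\tau((BR)^2)=\tau((FR)^2)+o(\alpha^2\eta)$. Feynman's parametrization of the product of two resolvents gives

$$\tau((FR)^2)=\frac{\alpha^2\eta^2}{2\pi}\sum_{j=1}^n\int_0^1\frac{ds}{s(1-s)|q_j|^2-1-i\eta}.$$

The imaginary part of the integrand is positive, and it is $\gtrsim1/\eta$ for $|s-1/2|\le\sqrt\eta$. Hence $\operatorname{Im}\tau((FR)^2)\gtrsim\alpha^2\eta$, with a constant independent of $c$.

Fix $c$ small enough. Then $|\int\xi f\,dE|\gtrsim\alpha^2\eta$. Since $|\xi|\le\|B\|/4\pi$, the range $|E|>1/2$ contributes $O(\eta\mu)=o(\alpha^2\eta)$. As $\int f\,dE=\pi$, we conclude that $|\xi(E)|\gtrsim\alpha^2\eta$ for some $|E|\le1/2$.

Restoring $B''$ changes the counting function by at most the trace of its support projection, which is $o(\alpha^2\eta)$. Finally, $\alpha^2\eta=c^2\delta^{4/3}L^{-4/3}$. The lemma follows with $V_1(x)=\lambda F(\sqrt\lambda\,x)$ and $\lambda'=(1+E)\lambda$. ∎

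**Theorem 3.5.** *There is a continuous limit-periodic potential $V$ on $\mathbb R^2$, of mean zero and with arbitrarily small supremum norm, such that*

$$\limsup_{\lambda\to\infty}\ \lambda^{1/3}(\log\lambda)^2\,\Big|N(\lambda)-\frac\lambda{4\pi}\Big|=\infty .$$

*Proof.* Start from $0$ and apply 3.4 repeatedly. We obtain trigonometric polynomials $V_1,V_2,\dots$, each period a multiple of the preceding one, and energies $\lambda_n\to\infty$. At step $n$ we may choose the bound $\kappa_n$ for $|V_n|$ first, and then take $\lambda_n$ so large that

$$\big|N_{V_1+\dots+V_n}(\lambda_n)-\lambda_n/4\pi\big|\ge n\,\lambda_n^{-1/3}(\log\lambda_n)^{-2}.$$

Choose the $\kappa_j$ so that their sum is as small as we wish and $\sum_{j>n}\kappa_j<1/\lambda_n$ for every $n$. Let $V=\sum V_j$. By monotonicity in the potential,

$$N(\lambda_n-1/\lambda_n)\le N_{V_1+\dots+V_n}(\lambda_n)\le N(\lambda_n+1/\lambda_n).$$

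So the lower bound holds for $N$ at one of the points $\lambda_n\pm1/\lambda_n$, with a loss of at most $1/(4\pi\lambda_n)$. ∎

**Remark 3.6.** Let $\mathcal R(\delta)$ be the supremum of $|N(1)-(1-\bar V)/4\pi|$ over all potentials with $|V|\le\delta$. Theorem 3.2 and the case $V_0=0$ of Lemma 3.4 show, by scaling, that for small $\delta$

$$\delta^{4/3}\log^{-4/3}(1/\delta)\lesssim\mathcal R(\delta)\lesssim\delta^{4/3}\log^3(1/\delta).$$

We have not determined the power of the logarithm. The examples show that the exponent is optimal for the density of states. They do not show that it is optimal in Corollary 3.3, and we do not know whether a potential of size $\delta$ can open a gap of length $\delta^{4/3+o(1)}$ at energy $1$.
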